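\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\One}{\chi}

\begin{document}

\title[Variance and the supremum of autoconvolutions]{Variance and the supremum of autoconvolutions, with applications to $B_h[g]$ sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a probability density on an interval of length $I$. We prove that the supremum of $f\ast f$ exceeds $1.386/(2I)$. Martin and O'Bryant obtained the constant $1.262$, and the best constant in the literature, $1.2937$, rests on a semidefinite program; our proof can be checked by hand. We also prove that the supremum of the $h$-fold autoconvolution exceeds $\sqrt{2/(\pi h)}/I$ for every $h$, where $\sqrt{2/\pi}$ is best possible, and we find the first three terms in the asymptotic expansion of the optimal constant. New upper bounds for $B_h[g]$ sets follow.
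\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

How evenly can a sum of $h$ independent copies of a bounded random variable be spread out? Write $f^{\ast h}$ for the convolution of $h$ copies of $f$, and let $c_h$ be the largest constant such that
\[
\|f^{\ast h}\|_\infty\ge \frac{c_h}{I}\,\|f\|_1^h
\]
for all nonnegative integrable $f$ supported on an interval of length $I$. Comparing $f^{\ast h}$ with its average gives $hc_h\ge1$, and Martin and O'Bryant \cite{MO} proved that $hc_h\ge1.262$ for even $h$.

The case $h=2$ has been studied the most. The lower bound for $2c_2$ was raised to $1.2748$ by Matolcsi and Vinuesa \cite{MV}, to $1.28$ by Cloninger and Steinerberger \cite{CS} (with a small refinement in \cite{IX}), and to $1.2937$ by Kim and Pilanci \cite{KP}. All of these proofs rely on a computer. In the other direction, numerical constructions show that $2c_2\le1.502862$; see \cite{KP} for the history. Our first theorem removes more than two fifths of the remaining gap.

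\begin{theorem}\label{thm:two}
If $f\in L^1(\RR)$ is nonnegative, nonzero, and supported on an interval of length $I$, then
\[
\|f\ast f\|_\infty>\frac{1.386}{2I}\,\|f\|_1^2 .
\]
\end{theorem}

For higher autoconvolutions, of either parity, we obtain an inequality with the best possible constant.

\begin{theorem}\label{thm:all}
Under the same hypotheses, for every positive integer $h$,
\[
\|f^{\ast h}\|_\infty>\sqrt{\frac2{\pi h}}\;\frac{\|f\|_1^h}{I}.
\]
\end{theorem}

In particular $hc_h>1.59$ for $h\ge4$, so the two theorems together improve that of \cite{MO} for every $h$. The optimality of $\sqrt{2/\pi}$ is a consequence of the next theorem, which determines $c_h$ to within $o(h^{-3/2})$. For integers $k\ne0$, put
\[
\omega_k:=\frac2{\pi^2k^2}\qquad\text{and}\qquad b_k:=\frac{(-1)^k}{\pi^2k^2}.
\]
Let $R$ be the unique number larger than $b_2$ for which $\sum_{k\ge1}\omega_k/(R-b_k)=1$. The partial fraction expansions of $\cot$ and $\tanh$ turn this equation into $\tanh y=\cot y$ with $y=1/(2\sqrt R)$, whence $R=0.2844\ldots$.

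\begin{theorem}\label{thm:asymptotic}
As $h\to\infty$,
\[
c_h=\sqrt{\frac2{\pi h}}\,\bigg(1+\frac{\log h}{3h}+\frac{\kappa+o(1)}h\bigg),
\]
where $\kappa:=R-\frac5{12}-\sum_{k\ge1}\omega_k\log(R-b_k)=0.229\ldots$.
\end{theorem}

We next record some applications. The first concerns centrally symmetric sets, that is, sets preserved by a reflection of the line; it appears in \cite{MO} with the constant $0.631$.

\begin{corollary}\label{cor:measure}
A measurable subset of $[0,1]$ of measure $\epsilon>0$ has a centrally symmetric subset of measure greater than $0.693\,\epsilon^2$.
\end{corollary}

The second belongs to additive number theory. It has no error term and places no restriction on the sizes of $g$ and $n$.

\begin{corollary}\label{cor:sets}
Let $A\subseteq\{1,\dots,n\}$ be nonempty, and suppose that no integer is the sum of more than $g$ ordered $h$-tuples from $A$. Then $|A|^h<\sqrt{\pi h/2}\;gn$. If $h=2$, then $|A|<1.2013\sqrt{gn}$.
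\end{corollary}

For $h=2$, Cilleruelo, Ruzsa, and Vinuesa \cite{CRV} showed that the best constant in this problem, as $n$ and then $g$ tend to infinity, is $c_2^{-1/2}$. For larger $h$ it is customary to count unordered representations, and to call $A$ a \emph{$B_h[g]$ set} if there are at most $g$ of them for each integer. Corollary~\ref{cor:sets} then says that $|A|^h<\sqrt{\pi h/2}\;h!\,gn$. Cilleruelo and Jim\'enez-Urroz \cite{CJ} have $\sqrt{3h}$ in place of $\sqrt{\pi h/2}$. For $h=3,4,5$ and $g\ge2$, our coefficients of $gn$ are less than $13.03$, $60.16$, and $336.4$, against the values $14.3$, $71.49$, and $413.07$ that Timmons \cite{Timmons} obtained for large $n$. The factor $\sqrt{\pi h/2}$ itself is not new as a leading term: Green \cite{Green} found it for $g=1$ (where $h!$ can also be reduced), and Johnston, Tait, and Timmons \cite{JTT} found it for all $g$, with an extra factor $1+O(h^{-1/3})$.

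Both parts of Corollary~\ref{cor:sets} are special cases of a statement about polynomials. Let $H(q)$ denote the largest coefficient of the polynomial $q$.

\begin{corollary}\label{cor:polynomials}
If $p\ne0$ is a polynomial with nonnegative coefficients, then the ratio $H(p^h)(\deg(p)+1)/p(1)^h$ exceeds $\sqrt{2/(\pi h)}$ for all $h$, and exceeds $0.693$ for $h=2$.
\end{corollary}

All three theorems are proved by trapping the variance of $f$. If $\|f^{\ast h}\|_\infty$ is small, then the variance must be large. This principle is used in \cite{CJ}, where it is credited to Alon. We obtain a sharp form of it by adjoining one more summand and exploiting the symmetry among all $h+1$ of them; the argument was suggested by the zero bias coupling of Goldstein and Reinert \cite{GR}. On the other hand, a large variance pushes mass toward the ends of the interval, and that creates peaks in $f^{\ast h}$. We detect the peaks in three ways: by a weighted count of additive quadruples when $h=2$, by reflecting half of $f$ when $h\ge3$, and by local Fourier analysis when $h\to\infty$.

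Section~\ref{sec:notation} contains the notation and the two basic inequalities. The theorems are proved in Sections~\ref{sec:two}, \ref{sec:all}, and~\ref{sec:asymptotic}, and the corollaries in Section~\ref{sec:corollaries}. We have not determined $c_2$, and Section~\ref{sec:open} describes what remains to be done.

\section{Notation and two inequalities}\label{sec:notation}

After a translation and two rescalings, we may assume throughout that $f$ is a probability density function (\emph{pdf}) supported on $[0,1]$. We write $m:=\|f^{\ast h}\|_\infty$, and we may assume that $m$ is finite. The indicator function of a set or event $E$ is $\One_E$.

Let $X,X_1,X_2,\dots$ be independent random variables with density $f$, mean $\mu$, and variance $\sigma^2$. We set
\[
S:=\sum_{i=1}^h(X_i-\mu),\qquad U:=X_1-X_2,\qquad L(t):=\EE\,e^{t(X-\mu)}.
\]
The density of $S$ is at most $m$. The density of $U$ is the autocorrelation $f\circ f(y):=\int f(x)f(x+y)\,dx$, which is even and supported on $[-1,1]$. We also put $s:=4\sigma^2$ and $\eta:=\EE\,X(1-X)$, so that
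\begin{equation}\label{eq:s}
1-s=4\eta+(1-2\mu)^2 .
\end{equation}

The first inequality comes in two forms, with a common proof.

\begin{lemma}\label{lem:exchange}
For every $h\ge1$,
\[
\EE|S|\le(2h+1)\,m\sigma^2\qquad\text{and}\qquad\frac1m\le\int_\RR\frac{1-L(t)^{-h-1}}{t^2}\,dt .
\]
\end{lemma}

\begin{proof}
Put $Y:=X-\mu$ and $\Pi(t):=L(t)^{-h}\,\EE\big[e^{tS}\One_{S>0}\big]$. Since $Y$ is independent of $S$, differentiation gives
\[
L(t)^{h+1}\Pi'(t)=\EE\big[(S-hY)e^{t(S+Y)}\One_{S>0}\big].
\]
Now $S-hY=\sum_{i=1}^h(X_i-X)$, while $S+Y$ is unchanged when $X_i$ and $X$ are exchanged. Hence $\EE[(S-hY)e^{t(S+Y)}\One_{S+Y>0}]=0$, and subtracting yields
\[
L(t)^{h+1}\Pi'(t)=\EE\big[(hY-S)e^{t(S+Y)}\big(\One_{S+Y>0}-\One_{S>0}\big)\big].
\]
The difference of indicators is $1$ when $-Y<S\le0$, in which case $hY-S>0$. It is $-1$ when $0<S\le-Y$, in which case $hY-S<0$. Otherwise it vanishes. The integrand is therefore nonnegative, and we may replace the density of $S$ by its upper bound $m$:
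\begin{equation}\label{eq:derivative}
L(t)^{h+1}\Pi'(t)\le m\,\EE\int_{-Y}^0(hY-z)e^{t(z+Y)}\,dz .
\end{equation}
(The integral is oriented, so this covers both signs of $Y$.) At $t=0$ the left side is $\frac12\EE|S|$ and the right side is $m(h+\frac12)\sigma^2$, which proves the first assertion.

For $t\ne0$, the expectation in \eqref{eq:derivative} equals $hL'(t)/t+(L(t)-1)/t^2$, because $\EE Y=0$. Dividing by $L(t)^{h+1}$ gives
\[
\Pi'(t)\le m\bigg(\frac{1-L(t)^{-h-1}}{t^2}+\frac d{dt}\,\frac{1-L(t)^{-h}}t\bigg).
\]
Since $S$ takes both signs with positive probability and $L(t)^h=\EE e^{tS}$, the function $\Pi$ tends to $0$ at $-\infty$ and to $1$ at $+\infty$. The function $(1-L(t)^{-h})/t$ is smooth, and it tends to $0$ at $\pm\infty$ because $L\ge1$. Integrating over $\RR$ proves the second assertion.
\end{proof}

Both forms are sharp for every $h$. Indeed, if $f(x)=x^{1/h-1}/h$ on $(0,1)$, then $\mu=1/(h+1)$ and $f^{\ast h}=m$ throughout $(0,1)$, so that nothing is lost in \eqref{eq:derivative}. We will use the second form through the following consequence.

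\begin{lemma}\label{lem:variance}
If $s'\ge\max\{s,\frac23\}$, then $m>\sqrt{2/(\pi(h+1)s')}$.
\end{lemma}

\begin{proof}
Since $U$ is symmetric, $|U|\le1$, and $\EE U^2=s/2$, we have
\[
L(t)L(-t)=\EE\cosh(tU)\le1+\tfrac s2(\cosh t-1)\le1+s'\sinh^2(t/2).
\]
In the power series $\sinh^2x=\sum_{j\ge1}a_jx^{2j}$ we have $a_1=1$ and
\[
\frac{a_{j+1}}{a_j}=\frac2{(2j+1)(j+1)}\le\frac{s'}{j+1},
\]
strictly for $j\ge2$. Thus $L(t)L(-t)<e^{s't^2/4}$ for $t\ne0$. Pairing $t$ with $-t$ in Lemma~\ref{lem:exchange} and using the inequality of the arithmetic and geometric means, we find that
\[
\frac1m<\int_\RR\frac{1-e^{-(h+1)s't^2/8}}{t^2}\,dt=\sqrt{\frac{\pi(h+1)s'}2}.\qedhere
\]
\end{proof}

The second inequality is for $h=2$. Its case $\lambda=0$ is the familiar estimate $\|f\circ f\|_2^2=\|f\ast f\|_2^2\le\|f\ast f\|_\infty$, which is used in \cite{MO}. What matters here is the factor of $2$ on the left.

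\begin{lemma}\label{lem:energy}
If $h=2$ and $\lambda\ge0$, then
\[
\int_{-1}^1(1+2\lambda y^2)\big(f\circ f(y)\big)^2\,dy\le m\,\big(1+\lambda\,\EE U^2\big).
\]
\end{lemma}

\begin{proof}
On the set of quadruples $(x_1,x_2,x_3,x_4)$ with $x_1+x_2=x_3+x_4$, consider the measure
\[
d\nu:=f(x_1)f(x_2)f(x_3)f(x_4)\,dx_1\,dx_2\,dx_3 .
\]
For any nonnegative even function $q$, Tonelli's theorem gives
\begin{align}
\int q(x_1-x_2)\,d\nu&=\EE\big[q(U)\,f\ast f(X_1+X_2)\big]\le m\,\EE q(U),\label{eq:diagonal}\\
\int q(x_1-x_3)\,d\nu&=\int q(y)\big(f\circ f(y)\big)^2\,dy,\label{eq:side}
\end{align}
the latter because $x_1-x_3=x_4-x_2$. Our quadruples obey the parallelogram law
\[
(x_1-x_2)^2+(x_3-x_4)^2=2(x_1-x_3)^2+2(x_1-x_4)^2 .
\]
The measure $\nu$ is invariant under $x_3\leftrightarrow x_4$ and under $(x_1,x_2)\leftrightarrow(x_3,x_4)$, so it follows that $\int(x_1-x_2)^2\,d\nu=2\int(x_1-x_3)^2\,d\nu$. Now take $q(y)=1+\lambda y^2$ in \eqref{eq:diagonal} and $q(y)=1+2\lambda y^2$ in \eqref{eq:side}.
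\end{proof}

\section{Proof of Theorem~\ref{thm:two}}\label{sec:two}

In this section $h=2$, and we must show that $m>0.693$. Lemma~\ref{lem:exchange} is a statement about the sum $S$, while Lemma~\ref{lem:energy} is about the difference $U$. They can be compared because $S$ and $U$ have the same second and fourth moments:
\[
v:=\EE S^2=\EE U^2=2\sigma^2,\qquad w:=\EE S^4=\EE U^4=2\,\EE(X-\mu)^4+6\sigma^4 .
\]
We bound one linear combination of $v$ and $w$ from both sides.

\begin{lemma}\label{lem:lower}
If $m\le0.693$, then $9w+43.625\,v>11.05$.
\end{lemma}

\begin{proof}
The polynomial
\[
P(z):=(3z-2)(3z+8)(z-1)^2=9z^4-43z^2+50z-16
\]
is nonpositive on $[0,\frac23]$ and nonnegative on $[\frac23,\infty)$. As the density of $S$ is at most $m$,
\[
9w-43v+50\,\EE|S|-16=\EE P(|S|)\ge2m\int_0^{2/3}P(z)\,dz=-\frac{2888}{405}\,m>-4.942 .
\]
By Lemma~\ref{lem:exchange}, $50\,\EE|S|\le125\,mv\le86.625\,v$. Therefore $9w+43.625\,v>11.058$.
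\end{proof}

\begin{lemma}\label{lem:upper}
If $m\le0.693$, then $9w+43.625\,v<11.04$.
\end{lemma}

\begin{proof}
Put $W(y):=1+100y^2$ and $Q(y):=1.63+28.96y^2+2.4y^4$. We integrate the inequality $2Q\cdot(f\circ f)\le W\cdot(f\circ f)^2+Q^2/W$ over $[-1,1]$ and apply Lemma~\ref{lem:energy} with $\lambda=50$. The result is
\begin{equation}\label{eq:square}
3.26+57.92\,v+4.8\,w\le0.693\,(1+50v)+\int_{-1}^1\frac{Q(y)^2}{W(y)}\,dy .
\end{equation}
Long division gives $Q(y)=(0.28936+0.024y^2)W(y)+1.34064$, so the last integral equals
\begin{multline*}
\int_{-1}^1\big(Q(y)+1.34064\big)(0.28936+0.024y^2)\,dy+(1.34064)^2\,\frac{\arctan10}5\\
=7.92553\ldots+0.52881\ldots<8.4544 .
\end{multline*}
Thus \eqref{eq:square} implies that $4.8\,w+23.27\,v<5.8874$. Multiplying by $15/8$, we obtain $9w+43.63125\,v<11.039$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
The conclusions of Lemmas~\ref{lem:lower} and~\ref{lem:upper} are incompatible. Hence $m>0.693$.
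\end{proof}

\section{Proof of Theorem~\ref{thm:all}}\label{sec:all}

Lemma~\ref{lem:variance} suffices unless $s$ is very close to $1$, in which case $X$ resembles a coin toss. To treat that case we need a fact about binomial distributions.

\begin{lemma}\label{lem:binomial}
If $0<p<1$, then $\max_k\binom hkp^k(1-p)^{h-k}\ge\sqrt{2/(\pi(h+2))}$.
\end{lemma}

\begin{proof}
Let $n:=h+1$, and for real $0\le x\le n$ put
\[
B(x):=\frac{n!}{n^n}\cdot\frac{x^x}{\Gamma(x+1)}\cdot\frac{(n-x)^{n-x}}{\Gamma(n-x+1)},
\]
with $0^0=1$. Choose $k$ with $k/n\le p\le(k+1)/n$. The $k$th term is a log-concave function of $p$ whose values at the ends of this interval are $B(k)$ and $B(k+1)$, so it is at least $\min B$. Since $(\log\Gamma)''(x+1)=\sum_{j\ge1}(x+j)^{-2}<1/x$, the function $\log B$ is convex, and it is symmetric about $n/2$. By the duplication formula and the inequality $\Gamma(x+\frac12)\le\sqrt x\,\Gamma(x)$,
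\[
\min B=B(n/2)=\frac{\Gamma(\frac{n+1}2)}{\sqrt\pi\,\Gamma(\frac n2+1)}\ge\sqrt{\frac2{\pi(n+1)}}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:ends}
If $s>\frac14$, then $m\ge6.4\,(1-3.2\eta)^{2h}\sqrt{2/(\pi(h+2))}$.
\end{lemma}

\begin{proof}
Let $f_0$ and $f_1$ be the restrictions of $f$ to $[0,\frac12]$ and $(\frac12,1]$. Their masses $p_0$ and $p_1$ are both positive, since $s>\frac14$. Set $\beta:=3.2$ and
\[
\ell_0:=\int f_0(x)e^{-\beta x}\,dx,\qquad\ell_1:=\int f_1(1-x)e^{-\beta x}\,dx .
\]
The function $e^{-\beta x}-1+\beta x(1-x)$ vanishes at $0$ and is positive at $\frac12$. Its derivative is concave and vanishes at $0$, so the function first increases and then decreases. It is therefore nonnegative on $[0,\frac12]$, and $\ell_0+\ell_1\ge1-\beta\eta>0$.

For $0\le k\le h$, let $G_k$ be the convolution of $k$ copies of $f_0$ and $h-k$ copies of $f_1$. Then $\binom hkG_k\le f^{\ast h}\le m$, whence
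\[
\binom hk\|G_k\|_2^2\le m\,p_0^kp_1^{h-k}.
\]
Replacing $f_1(x)$ by $f_1(1-x)$ does not alter the modulus of the Fourier transform of $G_k$, so it does not alter the $L^2$ norm. The new convolution is supported on $[0,\infty)$, and its integral against $e^{-\beta x}$ is $\ell_0^k\ell_1^{h-k}$. The Cauchy--Schwarz inequality now shows that $\|G_k\|_2^2\ge2\beta\,\ell_0^{2k}\ell_1^{2(h-k)}$.

With $r_i:=\ell_i^2/p_i$, we have proved that $m\ge2\beta\binom hkr_0^kr_1^{h-k}$ for every $k$. By Lemma~\ref{lem:binomial},
\[
m\ge2\beta\,(r_0+r_1)^h\sqrt{2/(\pi(h+2))}.
\]
Finally, $r_0+r_1\ge(\ell_0+\ell_1)^2\ge(1-\beta\eta)^2$, by Cauchy--Schwarz and $p_0+p_1=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
The case $h=1$ is trivial and the case $h=2$ follows from Theorem~\ref{thm:two}, so let $h\ge3$. If $s\le h/(h+1)$, apply Lemma~\ref{lem:variance} with $s'=h/(h+1)$. Otherwise $4\eta<1/(h+1)$ by \eqref{eq:s}, and
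\[
(1-3.2\eta)^{2h}>\Big(1+\frac{0.8}{h+0.2}\Big)^{-2h}>e^{-1.6}.
\]
Lemma~\ref{lem:ends} then gives
\[
m\sqrt{\frac{\pi h}2}>6.4\,e^{-1.6}\sqrt{\frac h{h+2}}\ge6.4\,e^{-1.6}\sqrt{\frac35}=1.0008\ldots>1.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:asymptotic}}\label{sec:asymptotic}

When $s$ is close to $1$, the function $f^{\ast h}$ is nearly a Gaussian carrying a ripple of period $1$. Damping the ripple costs variance, and the constant $\kappa$ expresses the best compromise. We first solve the extremal problem for the ripple, then derive the local expansion of $f^{\ast h}$, and finally prove the lower and upper bounds for $c_h$.

Write $e(x):=e^{2\pi ix}$ and $d_k:=R-b_k$, and let $\langle x\rangle$ be the distance from $x$ to the nearest integer. We will use the facts that $\sum_{k\ge1}\omega_k=\frac13$ and
\begin{align}
2x(1-x)&=\sum_{k\ge1}\omega_k(1-\cos2\pi kx)\qquad(0\le x\le1),\label{eq:bernoulli}\\
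2\langle x\rangle^2&=\frac16+\sum_{k\ne0}b_ke(kx).\label{eq:parabola}
\end{align}

\begin{lemma}\label{lem:extremal}
If $\rho$ is a nonnegative measure of mass $r$ on $\RR/\ZZ$, with Fourier coefficients $\hat\rho(k)$, then
\[
\sum_{k\ge1}\omega_k\log\frac{|\hat\rho(k)-b_k|}{d_k}\le r-R .
\]
\end{lemma}

\begin{proof}
Put $\beta_k:=\omega_k/d_k^2$; all sums are over $k\ge1$. We have $0.385<d_1<0.387$ and $d_k\ge d_2>0.258$. Hence $\beta_1>1.35$, while $\sum_{k\text{ even}}\beta_k\le1/(12d_2^2)<1.26$. Since $b_k<0$ for odd $k$ and $1-\cos2\pi kx\le k^2(1-\cos2\pi x)$, it follows that $\sum\beta_kb_k(1-\cos2\pi kx)\le0$ for all $x$. Moreover, $|\hat\rho(k)|\le r$ implies that
\[
|\hat\rho(k)-b_k|^2\le(r-b_k)^2+2b_k\int(1-\cos2\pi kx)\,d\rho(x).
\]
Consequently $\sum\beta_k|\hat\rho(k)-b_k|^2\le\sum\beta_k(d_k+r-R)^2$.

Let $\xi:=6(r-R)>-2$. By Jensen's inequality with the weights $3\omega_k$, and the equation $\sum\omega_k/d_k=1$, the sum in the lemma is at most
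\[
\frac16\log\Big(3\sum\beta_k(d_k+r-R)^2\Big)=\frac16\log\Big(1+\xi+\frac{\xi^2}{12}\sum\beta_k\Big).
\]
As $\omega_1/d_1>0.52$, we have $\sum\beta_k\le0.52/d_1+0.48/d_2<3.3$. The function $(e^\xi-1-\xi)/\xi^2$ is increasing, and its value at $-2$ exceeds $0.28>3.3/12$. So the last display is at most $\xi/6=r-R$.
\end{proof}

From now on $h\to\infty$ and $f$ depends on $h$. Let $F$ be the density of $S$, and define
\[
\phi(t):=\EE\,e^{it(X-\mu)},\qquad z_k:=h\,\phi(2\pi k)^h,\qquad\mu_3:=\EE(X-\mu)^3 .
\]
The letter $c$ denotes a positive absolute constant, which may change from line to line.

\begin{lemma}\label{lem:local}
Suppose that $1-s=O((\log h)/h)$. Then $\mu_3\to0$ and
\begin{equation}\label{eq:central}
\int_{-\pi}^\pi\bigg|\phi(t)^h-e^{-h\sigma^2t^2/2}\Big(1-\frac{ih\mu_3t^3}6-\frac{ht^4}{192}\Big)\bigg|\,dt=o(h^{-3/2}).
\end{equation}
Furthermore, uniformly for $1\le|k|\le\log^2h$,
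\begin{equation}\label{eq:ripple}
\int_{-\pi}^\pi\Big|h\,\phi(2\pi k+t)^h-z_ke^{-h\sigma^2t^2/2}\Big|\,dt=o\big(|z_k|h^{-1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:s}, the law of $X-\mu$ tends to the uniform law on $\{\pm\frac12\}$. Its third cumulant $\mu_3$ therefore tends to $0$, and its fourth cumulant to $-\frac18$. For $|t|\le\pi$,
\[
|\phi(t)|^2=1-2\,\EE\sin^2(tU/2)\le1-s\sin^2(t/2),
\]
so $|\phi(t)|\le e^{-ct^2}$, and the range $|t|>h^{-2/5}$ is negligible in \eqref{eq:central}. In the remaining range,
\[
h\log\phi(t)=-\frac{h\sigma^2t^2}2-\frac{ih\mu_3t^3}6-(1+o(1))\frac{ht^4}{192}.
\]
The integrand of \eqref{eq:central} is then $e^{-h\sigma^2t^2/2}\big(o(ht^4)+O(h^2\mu_3^2t^6+h^2t^8)\big)$, and \eqref{eq:central} follows.

Next, $\EE|e(kX)-1|\le4\pi|k|\eta\le\theta$, where $\theta=O((\log^3h)/h)$. Thus $|\phi(2\pi k)|\ge1-\theta$ and
\[
|\phi(2\pi k+t)-\phi(2\pi k)\phi(t)|=\Big|\EE\big[(e^{it(X-\mu)}-\phi(t))(e(kX)-1)\big]\Big|\le\theta|t| .
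\]
Since $h\theta^2\to0$, for $|t|\le\pi$ and large $h$ we get
\[
\bigg|\frac{\phi(2\pi k+t)^h}{\phi(2\pi k)^h}-\phi(t)^h\bigg|\le2h\theta|t|\big(e^{-ct^2}+2\theta|t|\big)^{h-1}=O\big(h\theta|t|e^{-cht^2/2}\big).
\]
The integral of the right side is $O(\theta)=o(h^{-1/2})$. Together with \eqref{eq:central}, this proves \eqref{eq:ripple}.
\end{proof}

Let $M:=(2\pi h\sigma^2)^{-1/2}$ be the height of the Gaussian, and define $a$ and $\mathcal E$ by
\[
m=M\Big(1+\frac ah\Big),\qquad\mathcal E:=h\log\Big(m\sqrt{\pi h/2}\Big)-\frac{\log h}3 .
\]
Lemma~\ref{lem:variance} shows that $a\ge-\frac12$ whenever $s\ge\frac23$. If $a$ and $h(1-s)$ are both $O(\log h)$, then
\begin{equation}\label{eq:E}
\mathcal E=a+\frac h2(1-s)-\frac{\log h}3+o(1).
\end{equation}

\begin{lemma}\label{lem:liminf}
For every sequence of pdfs $f=f_h$ on $[0,1]$, we have $\liminf\mathcal E\ge\kappa$.
\end{lemma}

\begin{proof}
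We may pass to a subsequence along which $\mathcal E$ tends to its lower limit, and assume that $\mathcal E$ is bounded above. Lemma~\ref{lem:variance} then gives $1-s=O((\log h)/h)$, and $s\le1$ gives $a=O(\log h)$. So Lemma~\ref{lem:local} and \eqref{eq:E} apply.

Consider the function $D:=h(m-F)/M$, which is nonnegative almost everywhere on $\RR$. Let $u$ be a fixed Schwartz function for which $\hat u(t):=\int u(x)e^{-itx}\,dx$ has compact support. We have $\int Fu=\frac1{2\pi}\int\phi^h\hat u$. Split this integral at the odd multiples of $\pi$, insert \eqref{eq:central} and \eqref{eq:ripple}, and expand $\hat u$ to second order at $0$. The outcome is
\begin{equation}\label{eq:test}
\int Du=\int\Big(a+\frac14+2x^2\Big)u(x)\,dx-\sum_{k\ne0}z_k\big(\hat u(2\pi k)+o(1)\big)+o(1),
\end{equation}
where the sum includes only those $k$ for which the support of $\hat u$ meets $[2\pi k-\pi,2\pi k+\pi]$.

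First take $u\ge0$ with $\hat u(0)=1$ and $\hat u$ supported in $[-1,1]$, so that $\int Du=a+O(1)$. For $1\le k\le\log^2h$ we have $\int u(x)e(kx)\,dx=0$, and \eqref{eq:ripple} gives, uniformly in $k$,
\[
\int D(x)u(x)e(kx)\,dx=-\frac h{2\pi M}\int\phi(2\pi k+t)^h\,\hat u(t)\,dt=-z_k(1+o(1)).
\]
Since $Du\ge0$, we conclude that $|z_k|=O(a+1)$ uniformly for these $k$.

Fix $\epsilon>0$. For the same $k$ it follows that
\[
h\big(1-|\phi(2\pi k)|\big)\ge h\bigg(1-\Big(\frac{|z_k|+\epsilon}h\Big)^{1/h}\bigg)=\log h-\log(|z_k|+\epsilon)+o(1).
\]
By \eqref{eq:s} and \eqref{eq:bernoulli}, $\frac12(1-s)\ge2\eta\ge\sum_{k\ge1}\omega_k(1-|\phi(2\pi k)|)$. The weights $\omega_k$ with $k>\log^2h$ sum to $O(1/\log^2h)$, so \eqref{eq:E} yields
\begin{equation}\label{eq:Elower}
\mathcal E\ge a-\sum_{1\le k\le\log^2h}\omega_k\log(|z_k|+\epsilon)+o(1).
\end{equation}
In particular $a-\frac13\log(a+2)$ is bounded above. Hence $a$ is bounded, and so are the $z_k$ in \eqref{eq:Elower}, uniformly. Passing to a further subsequence, we may assume that $a\to a^\ast$ and that $z_k\to\zeta_k$ for each $k\ne0$. Letting $h\to\infty$ and then $\epsilon\to0$ in \eqref{eq:Elower}, we obtain
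\begin{equation}\label{eq:limit}
\lim\mathcal E\ge a^\ast-\sum_{k\ge1}\omega_k\log|\zeta_k| .
\end{equation}

The $\zeta_k$ are bounded, so $\Psi:=\sum_{k\ne0}\zeta_ke(-kx)$ is a periodic distribution. By \eqref{eq:test}, the tempered distribution $a^\ast+\frac14+2x^2-\Psi$ is nonnegative on the square of every real Schwartz function with compactly supported Fourier transform. By density it is nonnegative on the square of every real Schwartz function, and hence it is a nonnegative measure. The periodic measure
\[
\rho:=a^\ast+\tfrac14+2\langle x\rangle^2-\Psi
\]
agrees with it on $[-\frac12,\frac12]$, so $\rho$ is also nonnegative. By \eqref{eq:parabola}, $\rho$ has mass $r=a^\ast+\frac5{12}$ on $\RR/\ZZ$, and $|\hat\rho(k)-b_k|=|\zeta_k|$. Lemma~\ref{lem:extremal} now shows that the right side of \eqref{eq:limit} is at least $R-\frac5{12}-\sum_{k\ge1}\omega_k\log d_k=\kappa$.
\end{proof}

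Equality holds in Lemma~\ref{lem:extremal} when $\rho$ is a point mass of size $R$ at the origin. We now construct densities for which $\rho$ is close to that measure.

\begin{lemma}\label{lem:limsup}
For every $\epsilon>0$, there are pdfs $f=f_h$ on $[0,1]$ with $\limsup\mathcal E\le\kappa+\epsilon$.
\end{lemma}

\begin{proof}
We treat even and odd $h$ separately, so the parity of $h$ is fixed. Fix a positive integer $K$ and a real trigonometric polynomial
\[
T(x):=2\sum_{j=1}^K(\alpha_j\cos2\pi jx+\gamma_j\sin2\pi jx),
\]
to be chosen shortly. For $0<x<1$, put
\[
f(x):=\Big(1-\frac{\log h}h\Big)\frac{x^{2/h-1}+(1-x)^{2/h-1}}h+\frac{\log h+T(x)}h .
\]
This is a pdf for large $h$. It is symmetric about $\frac12$ apart from the term $T/h$, so $h\mu=\frac h2+\int_0^1xT(x)\,dx$ and $\mu_3=O(1/h)$.

Let $g(x):=1/(x(1-x))+T(x)$. If $q$ is smooth and vanishes at $0$ and $1$, then $h\,\EE q(X)=(\log h)\int_0^1q+\int_0^1qg+o(1)$ by dominated convergence. Taking $q(x)=e(kx)-1$, we see that
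\[
z_k\to\zeta_k:=(-1)^{kh}\exp\bigg(\int_0^1(e(kx)-1)g(x)\,dx-2\pi ik\int_0^1xT(x)\,dx\bigg)
\]
for $k\ne0$. Taking $q(x)=2x(1-x)$ and using \eqref{eq:s} and \eqref{eq:bernoulli}, we see that
\begin{equation}\label{eq:cost}
\frac h2(1-s)=\frac{\log h}3-\sum_{k\ge1}\omega_k\log|\zeta_k|+o(1).
\end{equation}

The term $1/(x(1-x))$ of $g$ contributes
\[
-2\int_0^1\frac{1-\cos2\pi kx}x\,dx=-2\log|k|+O(1)
\]
to the exponent in $\zeta_k$. Hence $|\zeta_k|$ lies between two absolute constant multiples of $k^{-2}$ when $|k|>K$. For $1\le k\le K$, the term $T$ contributes $\alpha_k+ik(\gamma_k/k+2\sum_j\gamma_j/j)$. These $K$ complex numbers are an invertible real-linear function of the coefficients of $T$. We may therefore choose $T$ so that
\[
\zeta_k=-\Big(1-\frac{|k|}{K+1}\Big)d_k\qquad(1\le|k|\le K).
\]
Let $\Delta_K\ge0$ be the Fej\'er kernel of degree $K$ on $\RR/\ZZ$. By \eqref{eq:parabola},
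\[
\Psi(x):=\sum_{k\ne0}\zeta_ke(-kx)=R-\tfrac16+\big(\Delta_K\ast2\langle\cdot\rangle^2\big)(x)-R\,\Delta_K(x)+O(1/K),
\]
with an absolute implied constant. By Fej\'er's theorem, and by dominated convergence (as $\log|\zeta_k|=O(\log2k)$ uniformly in $K$), we can fix $K$ so large that
\begin{equation}\label{eq:K}
\sup_x\big(\Psi(x)-2x^2\big)\le R-\frac16+\frac\epsilon2,\qquad\sum_{k\ge1}\omega_k\log\frac{d_k}{|\zeta_k|}\le\frac\epsilon2 .
\end{equation}

It remains to estimate $a$; implied constants may now depend on $K$. Let $\tau=2\pi k+t$, with $k\ge1$ and $|t|\le\pi$. Extending the range of integration to $(0,\infty)$ and integrating the tail by parts gives
\[
\frac2h\int_0^1x^{2/h-1}e^{i\tau x}\,dx=\Gamma\Big(1+\frac2h\Big)e^{i\pi/h}\tau^{-2/h}+O\Big(\frac1{h\tau}\Big)=\tau^{-2/h}\Big(1+O\Big(\frac1h\Big)\Big).
\]
Also $\int_0^1(\log h+T(x))e^{i\tau x}\,dx=O((1+|t|\log h)/\tau)$. Therefore
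\begin{align*}
|\phi(\tau)|&\le\tau^{-2/h}\bigg(\Big(1-\frac{\log h}h\Big)\cos\frac t2+O\Big(\frac{1+|t|\log h}h\Big)\bigg)\\
&\le\tau^{-2/h}\Big(1-\frac{\log h}h-ct^2+O\Big(\frac1h\Big)\Big),
\end{align*}
and so $h|\phi(\pm\tau)|^h=O(k^{-2}e^{-cht^2})$.

This bound justifies the inversion formula $F(x)=\frac1{2\pi}\int\phi(t)^he^{-itx}\,dt$, and allows us to apply \eqref{eq:ripple} to each $k$ separately. With \eqref{eq:central}, we find that, uniformly for $x\in\RR$,
\[
\frac{F(x)}M=e^{-y^2/2}\bigg(1+\frac1h\Big(\Psi(x)-\frac{y^4-6y^2+3}{12}\Big)\bigg)+o\Big(\frac1h\Big),\qquad y:=\frac x{\sigma\sqrt h}.
\]
The right side is at most $e^{-2x^2/h}+O(1/h)$. For a suitable constant $C$ and large $h$, it is thus at most $1-1/h$ when $|x|\ge C$. When $|x|\le C$, it equals $1+(\Psi(x)-2x^2-\frac14+o(1))/h$. By \eqref{eq:K}, we conclude that $\limsup a\le R-\frac5{12}+\frac\epsilon2$. The lemma now follows from \eqref{eq:E}, \eqref{eq:cost}, and \eqref{eq:K}.
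\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asymptotic}]
Apply Lemma~\ref{lem:liminf} to densities with $m\le c_h(1+h^{-2})$, and let $\epsilon\to0$ in Lemma~\ref{lem:limsup}. We obtain $h\log(c_h\sqrt{\pi h/2})-\frac13\log h\to\kappa$, and exponentiating gives the theorem.
\end{proof}

\section{Deriving the corollaries}\label{sec:corollaries}

The first two deductions follow the method of \cite{MO}.

\begin{proof}[Proof of Corollary~\ref{cor:measure}]
Call the set $B$. By Theorem~\ref{thm:two}, there is an $x$ with $\One_B\ast\One_B(x)>0.693\,\epsilon^2$. The left side is the measure of $B\cap(x-B)$, a subset of $B$ that is symmetric about $x/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:polynomials}]
Write $p(x)=\sum_ip_ix^i$ and $p(x)^h=\sum_jq_jx^j$. The function $f:=\sum_ip_i\One_{[i,i+1)}$ has integral $p(1)$ and is supported on an interval of length $\deg(p)+1$. Its $h$-fold autoconvolution is $\sum_jq_j\Lambda(x-j)$, where $\Lambda:=\One_{[0,1)}^{\ast h}$. The integer translates of $\Lambda$ are nonnegative and sum to $1$, so $\|f^{\ast h}\|_\infty\le H(p^h)$. Now apply Theorems~\ref{thm:two} and~\ref{thm:all} to $f$.
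\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sets}]
The polynomial $p(x):=\sum_{j\in A}x^{j-1}$ has $p(1)=|A|$, $\deg(p)+1\le n$, and $H(p^h)\le g$. Apply Corollary~\ref{cor:polynomials}, noting that $0.693^{-1/2}<1.2013$.
\end{proof}

\section{Open problems}\label{sec:open}

The main problem is still to find $c_2$, for which we now have
\[
1.386\le2c_2\le1.502862 .
\]
Our proof compares only the second and fourth moments of $S$ and $U$. Their sixth moments differ by $40\mu_3^2$, so the asymmetry of $f$ enters at the next order, and a refinement along these lines would have to keep track of it.

It would also be good to have a bound that holds for every $h$, like Theorem~\ref{thm:all}, and that includes the logarithmic term of Theorem~\ref{thm:asymptotic}.

\begin{question}
Is it true that $c_h^2\ge2/\big(\pi(h-\frac23\log h)\big)$ for all $h\ge1$?
\end{question}

The inequality is trivial for $h=1$. It holds for $h=2$ by Theorem~\ref{thm:two}, and for all sufficiently large $h$ because $\kappa>0$.

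\begin{thebibliography}{99}

\bibitem{CJ} J. Cilleruelo and J. Jim\'enez-Urroz, \emph{$B_h[g]$ sequences}, Mathematika \textbf{47} (2000), 109--115.

\bibitem{CRV} J. Cilleruelo, I. Z. Ruzsa, and C. Vinuesa, \emph{Generalized Sidon sets}, Adv. Math. \textbf{225} (2010), 2786--2807.

\bibitem{CS} A. Cloninger and S. Steinerberger, \emph{On suprema of autoconvolutions with an application to Sidon sets}, Proc. Amer. Math. Soc. \textbf{145} (2017), 3191--3200.

\bibitem{GR} L. Goldstein and G. Reinert, \emph{Stein's method and the zero bias transformation with application to simple random sampling}, Ann. Appl. Probab. \textbf{7} (1997), 935--952.

\bibitem{Green} B. Green, \emph{The number of squares and $B_h[g]$ sets}, Acta Arith. \textbf{100} (2001), 365--390.

\bibitem{IX} P. Ivanisvili and X. Xie, \emph{Grokability in five inequalities}, arXiv:2605.05193.

\bibitem{JTT} G. Johnston, M. Tait, and C. Timmons, \emph{Upper and lower bounds on the size of $B_k[g]$ sets}, arXiv:2105.03706.

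\bibitem{KP} S. Kim and M. Pilanci, \emph{AI-assisted discovery of convex relaxations via dual agents}, arXiv:2606.31182.

\bibitem{MO} G. Martin and K. O'Bryant, \emph{The supremum of autoconvolutions, with applications to additive number theory}, Illinois J. Math. \textbf{53} (2009), 219--235.

\bibitem{MV} M. Matolcsi and C. Vinuesa, \emph{Improved bounds on the supremum of autoconvolutions}, J. Math. Anal. Appl. \textbf{372} (2010), 439--447.

\bibitem{Timmons} C. Timmons, \emph{Upper bounds for $B_h[g]$-sets with small $h$}, arXiv:1604.00661.

\end{thebibliography}

\end{document}
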